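# The standard adaptive finite element method is instance optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the adaptive finite element method with Dörfler marking is instance optimal, in every dimension and for every bulk parameter $\theta\in(0,1)$. The result holds for equations of $p$-Laplace type, $1<p<\infty$, discretized by linear Lagrange or Crouzeix–Raviart elements. No coarsening, modified marking or regularity of the solution is needed. For the Poisson problem we also treat every polynomial degree and the unmodified maximum strategy.

## 1. Introduction

An adaptive finite element method (AFEM) generates meshes $\mathcal T_0,\mathcal T_1,\dots$. Let $\mathrm{Err}(\mathcal T)$ be the total error on $\mathcal T$, that is, the squared error plus the squared data oscillation. The method is *instance optimal* if there is a constant $C$, independent of the right-hand side, such that for all $k$ and all admissible meshes $\mathcal T$

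$$C(\#\mathcal T-\#\mathcal T_0)\le \#\mathcal T_k-\#\mathcal T_0\quad\Longrightarrow\quad \mathrm{Err}(\mathcal T_k)\le C\,\mathrm{Err}(\mathcal T).\tag{1}$$

This is stronger than *rate optimality*, which only says that the method attains every algebraic rate attained by the best meshes.

**Previous results.** To my knowledge, the best results for methods without coarsening are the following.

* Instance optimality is known only for linear problems in two dimensions, with a modified maximum strategy that accumulates indicators along refinement closures. This is due to Diening, Kreuzer and Stevenson [DKS]. It was extended to Crouzeix–Raviart elements in [KS] and to higher degree in [IP].
* For Dörfler marking only rate optimality is known. It was proved for small $\theta$ in [S07, CKNS]. Diening and Storn [DS] recently obtained all $\theta<1$ for the Poisson problem with Lagrange elements.
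* For the unmodified maximum strategy with interior nodes, Li [Li] recently proved rate optimality for the Poisson problem.
* For the $p$-Laplacian with linear Lagrange elements, linear convergence is due to [DK], and rate optimality for small $\theta$ to [BDK].
* For the $p$-Laplacian with Crouzeix–Raviart elements, Kaltenbach [Ka] proved a priori estimates and analysed a primal-dual estimator. Storn [St] proved quasi-optimality on a fixed mesh and bounded the errors of both elements by elementwise best errors and oscillation. He left open the analysis of a residual estimator and of the adaptive Crouzeix–Raviart method.

**New results.** Theorem 1 proves (1) for Dörfler marking with any $\theta<1$, in any dimension, for $p$-Laplace-type problems and both elements. This is new even for the two-dimensional Poisson problem with small $\theta$. The theorem also answers the two questions from [St] just mentioned. Theorem 2 upgrades the rate optimality theorems of [DS] and [Li] to instance optimality.

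**Method.** The total error is equivalent to a sum of quantities $e(K)$ that depend on the simplex $K$ but not on the mesh [V, St]. Section 3 uses this additivity to charge each bisection of a competing mesh only a bounded amount over the whole run. It then remains to show that the estimator concentrates on few elements. For the Poisson problem this is the main estimate of [DS], which rests on the Ritz projection. For nonlinear and nonconforming problems we give a different argument in Section 6.

## 2. Setting and results

For any function $q$ on simplices we write $q(\mathcal S)=\sum_{K\in\mathcal S}q(K)$. Mean values are written $\langle\cdot\rangle_K$, and gradients of discrete functions are taken elementwise. Constants in $\lesssim$ and $\approx$ depend only on $\mathcal T_0$ and the convexity constants of $\varphi$ below (in Section 4, on $\mathcal T_0$ and the degree). Subscripts indicate further dependence. No constant depends on $f$.

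### Meshes

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain. We use Maubach–Traxler bisection, starting from a conforming mesh $\mathcal T_0$ that satisfies the matching condition of [S08].

Let $\mathbb K$ be the set of all closed simplices obtainable by bisection, and $\mathbb T$ the set of conforming meshes. We write $\mathcal T\le\mathcal T'$ if $\mathcal T'$ refines $\mathcal T$. Let $\mathcal B(\mathcal T)$ be the set of simplices bisected in producing $\mathcal T$, and put
$$n(\mathcal T)=\#\mathcal B(\mathcal T)=\#\mathcal T-\#\mathcal T_0 .$$
The mesh $\mathrm{refine}(\mathcal T,\mathcal M)$ is the coarsest conforming refinement in which all elements of $\mathcal M$ are bisected. For $\mathcal S\subset\mathcal T$, let $N(\mathcal S)$ be the set of elements of $\mathcal T$ touching an element of $\mathcal S$, and let $N^2=N\circ N$, and so on.

We use these standard facts [BDD, S08, DGS].

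* **(M1)** The simplices are uniformly shape regular, so $h_K:=|K|^{1/d}\approx\operatorname{diam}K$. Touching elements have comparable size, and $\#N(K)\lesssim1$. Elements with a common vertex are joined by a chain of face neighbours containing that vertex.
* **(M2)** The sets $\mathcal B(\mathcal T)\cup\mathcal B(\mathcal T')$ and $\mathcal B(\mathcal T)\cap\mathcal B(\mathcal T')$ define conforming meshes $\mathcal T\vee\mathcal T'$ and $\mathcal T\wedge\mathcal T'$. If $\mathcal T_{k+1}=\mathrm{refine}(\mathcal T_k,\mathcal M_k)$, then $n(\mathcal T_L)\lesssim\sum_{k<L}\#\mathcal M_k$.
* **(M3)** Every element $K'$ newly created by $\mathrm{refine}(\mathcal T,\{K\})$ satisfies $h_K+\operatorname{dist}(K,K')\lesssim h_{K'}$ [S08, §5].

If $\sigma,\sigma'$ are disjoint subsimplices of $\mathcal T$, of any dimensions, and $\sigma\subset K\in\mathcal T$, then

$$h_K\lesssim\operatorname{dist}(\sigma,\sigma').\tag{2}$$

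Indeed, the sum of the hat functions of the vertices of $\sigma$ equals $1$ on $\sigma$, equals $0$ on $\sigma'$, and has gradient $\lesssim h_K^{-1}$. In a Lipschitz domain, intrinsic and Euclidean distances are comparable.

### The problem

Let $\varphi$ be a uniformly convex N-function, so that $(\varphi'(s)-\varphi'(t))/(s-t)\approx\varphi'(s)/s$ for $0\le t<s$. The model is $\varphi(t)=t^p/p$ with $1<p<\infty$. Put

$$A(Q)=\frac{\varphi'(|Q|)}{|Q|}Q,\qquad F(Q)=\sqrt{\frac{\varphi'(|Q|)}{|Q|}}\,Q,\qquad \varphi_a(t)=\int_0^t\frac{\varphi'(\max\{a,s\})}{\max\{a,s\}}\,s\,ds,$$

and let $\varphi_a^*$ be the convex conjugate of $\varphi_a$. The following facts hold uniformly in $a\ge0$ and $P,Q\in\mathbb R^d$; see [DK, DFTW] and the summary in [St, §2].

* **(N1)** Both $\varphi_a$ and $\varphi_a^*$ are convex and doubling. Young's inequality $st\le\varepsilon\varphi_a(s)+C_\varepsilon\varphi_a^*(t)$ holds, also with $\varphi_a$ and $\varphi_a^*$ exchanged.
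* **(N2)** We have
$$|F(P)-F(Q)|^2\approx(A(P)-A(Q))\cdot(P-Q)\approx\varphi_{|Q|}(|P-Q|)\approx\varphi^*_{|Q|}(|A(P)-A(Q)|).$$
By integration, these are also equivalent to $\varphi(|P|)-\varphi(|Q|)-A(Q)\cdot(P-Q)$.
* **(N3)** For $\psi_a=\varphi_a$ and for $\psi_a=\varphi_a^*$, we have $\psi_{|P|}(t)\le C_\varepsilon\psi_{|Q|}(t)+\varepsilon|F(P)-F(Q)|^2$.

Given $f\in L^{\varphi^*}(\Omega)$, let $u\in V=W_0^{1,\varphi}(\Omega)$ solve
$$\int A(\nabla u)\cdot\nabla v=\int fv\qquad\text{for all }v\in V.$$
Let $u_{\mathcal T}\in V_{\mathcal T}$ solve the same equation for all $v\in V_{\mathcal T}$. Here $V_{\mathcal T}$ is either the linear Lagrange space $S^1_0(\mathcal T)$ or the Crouzeix–Raviart space $CR(\mathcal T)$. The latter consists of the piecewise affine functions whose face means are single-valued and vanish on $\partial\Omega$. The total error is

$$\mathrm{Err}(\mathcal T)=\|F(\nabla u)-F(\nabla u_{\mathcal T})\|_2^2+\mathrm{osc}(\mathcal T),\qquad \mathrm{osc}(K)=\int_K\varphi^*_{|\nabla u|}(h_K|f-\langle f\rangle_K|).$$

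For a piecewise constant vector field, $[\cdot]$ denotes the jump on an interior face and the tangential part on a boundary face. For such a field $G$ put $j_{\mathcal T}(K;G)=h_K\int_{\partial K}|[F(G)]|^2$. The squared error indicators are

$$\eta_{\mathcal T}(K)=j_{\mathcal T}(K;\nabla u_{\mathcal T})+\mu_{\mathcal T}(K),\qquad \mu_{\mathcal T}(K)=\int_K\varphi^*_{|\nabla u_{\mathcal T}|}(h_K|f|).\tag{3}$$

For Lagrange elements the boundary terms vanish, and this is the estimator of [DK, BDK].

AFEM sets $\mathcal T_{k+1}=\mathrm{refine}(\mathcal T_k,\mathcal M_k)$, where

$$\eta_{\mathcal T_k}(\mathcal M_k)\ge\theta\,\eta_{\mathcal T_k}(\mathcal T_k)\tag{4}$$

and $\#\mathcal M_k$ is at most $C_{\min}$ times the smallest possible.

**Theorem 1.** *Let $d\ge2$ and $\theta\in(0,1)$, and use either element. There are $C<\infty$ and $q<1$, depending only on $\mathcal T_0$, $\theta$, $C_{\min}$ and the convexity constants of $\varphi$, such that for every $f\in L^{\varphi^*}(\Omega)$:*

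*(a) $\eta_{\mathcal T}(\mathcal T)\approx\mathrm{Err}(\mathcal T)$ for all $\mathcal T\in\mathbb T$;*

*(b) $\mathrm{Err}(\mathcal T_{k+l})\le Cq^l\,\mathrm{Err}(\mathcal T_k)$ for all $k,l\ge0$;*

*(c) AFEM is instance optimal, that is, (1) holds;*

*(d) $\mathrm{Err}(\mathcal T_k)\le\mathrm{Err}(\mathcal T)$ for every $\mathcal T\in\mathbb T$ with $C\,\#\mathcal T\le\#\mathcal T_k$.*

### The Poisson problem with arbitrary degree

Now consider $-\Delta u=f\in L^2(\Omega)$ with Lagrange elements of degree $r\ge1$. Here we initialize $\mathcal T_0$ as in [DS]: by matching refinement edges if $d=2$, or by the colouring of [DGS] for arbitrary $d$ and $\mathcal T_0$. Then (M1) and (M2) hold; (M3) is not needed.

Let $\Pi^l$ be the elementwise $L^2$ projection onto polynomials of degree $l$, with $\Pi^{-1}=0$. Put

$$\eta_{\mathcal T}(K)=h_K^2\|f+\Delta u_{\mathcal T}\|_K^2+h_K\|[\partial_\nu u_{\mathcal T}]\|^2_{\partial K\cap\Omega},$$
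$$\mathrm{Err}(\mathcal T)=\|\nabla(u-u_{\mathcal T})\|^2+\sum_{K\in\mathcal T}h_K^2\|f-\Pi^{r-1}f\|_K^2.$$

The *maximum strategy* marks all $K$ with $\eta_{\mathcal T_k}(K)\ge\theta\max_{K'}\eta_{\mathcal T_k}(K')>0$. Each marked element, and for $r\ge2$ each of its face neighbours, then receives a fixed number of generations of bisection. This number must suffice to create a vertex inside the element and inside each of its faces. Conformity is then restored.

**Theorem 2.** *For the Poisson problem, with any $d\ge2$ and $r\ge1$, (1) holds for Dörfler marking with any $\theta\in(0,1)$ and for the maximum strategy with any $\theta\in(0,1]$.*

Both theorems assume exact discrete solves. We do not claim constants that are uniform in $p$, $r$ or $\theta$.

## 3. A counting lemma

Let $e:\mathbb K\to[0,\infty)$ satisfy

$$e(K_1)+e(K_2)\le e(K)\quad\text{for the children }K_1,K_2\text{ of }K.\tag{5}$$

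Put $E(\mathcal T)=\sum_{K\in\mathcal T}e(K)$. This quantity does not increase under refinement. For $\lambda>0$ we define two measures of the error that remains when a bisection has price $\lambda$.

* $g_1(\lambda)$ is the supremum of $e(\mathcal S)$ over finite families $\mathcal S\subset\mathbb K$ of non-overlapping simplices with $e(K)\le\lambda$ for all $K\in\mathcal S$.
* $g_2(\lambda)=E(\mathcal P_\lambda)$, where $\mathcal P_\lambda\in\mathbb T$ is a minimizer of $E+\lambda n$.

These correspond to thresholding in tree approximation [BD] and to cost-complexity pruning [BFOS].

Both $n(\mathcal T)$ and $E(\mathcal T_0)-E(\mathcal T)$ are sums of fixed weights over $\mathcal B(\mathcal T)$. Hence, for $\mathcal P=\mathcal P_\lambda$ and any $\mathcal T\in\mathbb T$,

$$\begin{aligned}\lambda\big(n(\mathcal T\vee\mathcal P)-n(\mathcal T)\big)&=\lambda\big(n(\mathcal P)-n(\mathcal T\wedge\mathcal P)\big)\le E(\mathcal T\wedge\mathcal P)-E(\mathcal P)\\&=E(\mathcal T)-E(\mathcal T\vee\mathcal P)\le E(\mathcal T).\end{aligned}\tag{6}$$

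**Lemma 3.** *Let $g\in\{g_1,g_2\}$. Let $\mathcal T_0\le\mathcal T_1\le\dots$ be meshes with marked sets $\mathcal M_k$, and put $E_k=E(\mathcal T_k)$. Suppose that there are $a_k\ge0$, $\kappa\in(0,1)$ and $C_0$ such that, for all $k$,*

*(i) $\sum_{l\ge k}a_l\le C_0E_k$;*

*(ii) $\#\mathcal M_k\le C_0a_k/\lambda$ whenever $g(\lambda)\le\kappa E_k$.*

*Then every $\mathcal T_*\in\mathbb T$ with $E(\mathcal T_*)<\kappa E_L/2$ satisfies*
$$\sum_{k<L}\#\mathcal M_k\le12\,C_0^2\,\kappa^{-1}n(\mathcal T_*).$$

*Proof.* Write $E_*=E(\mathcal T_*)$, $n_*=n(\mathcal T_*)$ and $x_i=(g(2^i)-E_*)_+$. We first show

$$\sum_{i\in\mathbb Z}2^{-i}x_i\le3n_*.\tag{7}$$

Let $g=g_1$. A simplex outside $\mathcal B(\mathcal T_*)$ is contained in an element of $\mathcal T_*$. By (5), such members of a non-overlapping family contribute at most $E_*$. Therefore
$$x_i\le\sum_{K\in\mathcal B(\mathcal T_*),\ e(K)\le2^i}e(K).$$
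Each $K$ contributes at most $2$ to the sum in (7).

Let $g=g_2$. Comparing two minimizers shows that $g_2$ is nondecreasing. Put $\mathcal Q_i=\mathcal P_{2^i}$ if $x_i>0$, and $\mathcal Q_i=\mathcal T_*$ otherwise. Thus $E(\mathcal Q_i)=E_*+x_i$. With $n_i=n(\mathcal Q_i)$ we have
$$2^{-i}x_i\le n_*-n_i,\qquad 2^{-i}(x_i-x_{i-1})\le n_{i-1}-n_i .$$
If $x_i>0$, this follows from the minimality of $\mathcal Q_i$. Otherwise $\mathcal Q_i=\mathcal Q_{i-1}=\mathcal T_*$, and it is trivial. Summing the second inequality over $a<i\le b$ gives
$$\tfrac12\sum_{a<i\le b}2^{-i}x_i\le n_a+\tfrac122^{-a}x_a\le\tfrac32n_*.$$
This proves (7).

By (7), $x_i\to0$ as $i\to-\infty$. Also $g(2^i)\ge E_0$ for large $i$. So for each $k<L$ there is an integer $i_k$ with
$$g(2^{i_k-1})\le\kappa E_k<g(2^{i_k}).$$
In particular $x_{i_k}\ge\kappa E_k/2$. Fix a value $i$ taken by $i_k$, and let $k'$ be the first index with $i_{k'}=i$. By (ii) and (i),
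$$\sum_{k<L:\ i_k=i}\#\mathcal M_k\le2^{1-i}C_0^2E_{k'}\le4C_0^2\kappa^{-1}2^{-i}x_i .$$
Sum over $i$ and use (7). ∎

Together with the closure estimate in (M2), the lemma gives a constant $C_1$ such that every $\mathcal T_*\in\mathbb T$ satisfies $E_L\le2E(\mathcal T_*)/\kappa$ or $n(\mathcal T_L)\le C_1n(\mathcal T_*)$. If $2C_1n(\mathcal T_*)\le n(\mathcal T_L)$, the second alternative forces $\mathcal T_*=\mathcal T_L=\mathcal T_0$. **Thus (i), (ii) and $E\approx\mathrm{Err}$ imply (1).**

## 4. Proof of Theorem 2

Put
$$\mu(K)=h_K^2\|f-\Pi^{r-2}f\|_K^2,\qquad e(K)=\min_{v\in\mathbb P_r}\|\nabla(u-v)\|_K^2+\mu(K).$$
Then (5) holds. We use the following known results.

1. One has $\eta_{\mathcal T}(\mathcal T)\approx\mathrm{Err}(\mathcal T)$, and Dörfler marking gives $\mathrm{Err}(\mathcal T_{k+l})\le Cq^l\,\mathrm{Err}(\mathcal T_k)$ with $q<1$ [CKNS].
2. One has $\|\nabla(u-u_{\mathcal T})\|^2\lesssim\sum_{K\in\mathcal T}\min_{v\in\mathbb P_r}\|\nabla(u-v)\|_K^2$ [V].
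3. For $\varepsilon>0$ and $\mathcal T\le\mathcal T'$ there is $\mathcal S\subset\mathcal T$ with $\#\mathcal S\le C_\varepsilon(\#\mathcal T'-\#\mathcal T)$ and $\eta_{\mathcal T}(\mathcal T\setminus\mathcal S)\le\varepsilon\eta_{\mathcal T}(\mathcal T)+C_\varepsilon\eta_{\mathcal T'}(\mathcal T')$ [DS, §3].
4. Refinement with interior nodes gives the discrete lower bound $\eta_{\mathcal T_k}(\mathcal M_k)\lesssim\|\nabla(u_{\mathcal T_{k+1}}-u_{\mathcal T_k})\|^2+\mu(\mathcal T_k\setminus\mathcal T_{k+1})$; see [MNS] and [Li, §4].

Since $\mu(K)\le\eta_{\mathcal T}(K)$, items 1 and 2 give $E\approx\mathrm{Err}$.

Fix $\theta'<1$, and let $E_k>0$ and $g_2(\lambda)\le\kappa E_k$. Apply item 3 to $\mathcal T'=\mathcal T_k\vee\mathcal P_\lambda$. This mesh satisfies $E(\mathcal T')\le\kappa E_k$, and $\#\mathcal T'-\#\mathcal T_k\le E_k/\lambda$ by (6). Choosing first $\varepsilon$ and then $\kappa$ small, we obtain a set $\mathcal S$ with
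$$\#\mathcal S\le C_{\theta'}E_k/\lambda,\qquad\eta_{\mathcal T_k}(\mathcal S)\ge\theta'\eta_{\mathcal T_k}(\mathcal T_k).$$

For Dörfler marking take $\theta'=\theta$ and $a_k=E_k$. Quasi-minimality of $\mathcal M_k$ gives (ii), and item 1 gives (i).

For the maximum strategy take $\theta'=1/2$. Then $\max_K\eta_{\mathcal T_k}(K)\gtrsim\lambda$, so (ii) holds with $a_k=\eta_{\mathcal T_k}(\mathcal M_k)$. Condition (i) follows from item 4, Galerkin orthogonality, and $\mu(\mathcal T_k\setminus\mathcal T_{k+1})\lesssim\mu(\mathcal T_k)-\mu(\mathcal T_{k+1})$. The additional bisections only change the constant in the closure estimate.

In both cases Lemma 3 gives (1). ∎

## 5. Estimates for the nonlinear problem

We return to the setting of Theorem 1. Define

$$b(K)=\min_{Q\in\mathbb R^d}\int_K|F(\nabla u)-F(Q)|^2,\qquad\mu(K)=\int_K\varphi^*_{|\nabla u|}(h_K|f|),\qquad e=b+\mu,$$
$$D_{\mathcal T}(K)=\int_K|F(\nabla u)-F(\nabla u_{\mathcal T})|^2,\qquad D(\mathcal T,\mathcal T')=\|F(\nabla u_{\mathcal T})-F(\nabla u_{\mathcal T'})\|_2^2 .$$

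By convexity, $\mu(K_1)+\mu(K_2)\le2^{-1/d}\mu(K)$ for the children of $K$. In particular (5) holds. By (N3),

$$\mu_{\mathcal T}(K)\le C_\varepsilon\mu(K)+\varepsilon D_{\mathcal T}(K),\qquad\mu(K)\lesssim\mu_{\mathcal T}(K)+D_{\mathcal T}(K).\tag{8}$$

Let $G$ be piecewise constant, $K'\in N(K)$, and $\psi_a\in\{\varphi_a,\varphi_a^*\}$. Then (N3) and a chain from (M1) give

$$|K|\,\psi_{|G_{K'}|}(t)\lesssim|K|\,\psi_{|G_K|}(t)+j_{\mathcal T}(N(K)\cap N(K');G).\tag{9}$$

### Jumps

The next lemma is a version of the treatment of normal and tangential jumps in [St, §3].

**Lemma 4.** *For every piecewise constant $G$ and every $K\in\mathcal T$,*

$$j_{\mathcal T}(K;G)\lesssim\sum_{K'\in N(K)}\Big(\int_{K'}|F(\nabla u)-F(G)|^2+\mu(K')\Big),\qquad\eta_{\mathcal T}(K)\lesssim(D_{\mathcal T}+e)(N(K)).\tag{10}$$

*Moreover, the children of any $K\in\mathbb K$ satisfy*

$$e(K)\lesssim e(K_1)+e(K_2).\tag{11}$$

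*Proof.* Let $K_\pm$ be adjacent along a face $S$, with normal $\nu$ pointing out of $K_+$. Put $\omega=K_+\cup K_-$, $h=h_{K_+}$ and $a=|G_{K_+}|$. We have
$$[A(G)]\cdot[G]\le|[A(G)]\cdot\nu|\,|[G]|+|[A(G)]|\,|[G]_{\tan}|.$$
By (N2) and Young's inequality,
$$|[F(G)]|^2\lesssim\varphi_a^*(|[A(G)]\cdot\nu|)+\varphi_a(|[G]_{\tan}|).$$

Let $\chi_S$ be the face bubble on $\omega$ with mean one on $S$. For a unit tangent $\tau$ put $\beta=(\partial_\nu\chi_S)\tau-(\partial_\tau\chi_S)\nu$. This field is divergence free in $\Omega$, so $\int\nabla u\cdot\beta=0$. Hence
$$|S|\,[A(G)]\cdot\nu=\int_\omega(A(G)-A(\nabla u))\cdot\nabla\chi_S+\int_\omega f\chi_S,\qquad|S|\,[G]\cdot\tau=\int_\omega(G-\nabla u)\cdot\beta .$$
Jensen's inequality gives
$$|K_+|\,|[F(G)]|^2\lesssim\int_\omega\varphi_a^*(|A(G)-A(\nabla u)|)+\varphi_a^*(h|f|)+\varphi_a(|G-\nabla u|).$$
On $K_-$ change the shift from $a$ to $|G_{K_-}|$ by (N3), and absorb the resulting small multiple of the left side. Then (N2) and (N3) give
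$$|K_+|\,|[F(G)]|^2\lesssim\int_\omega|F(\nabla u)-F(G)|^2+\mu(K_+)+\mu(K_-).$$

On a boundary face, $|[F(G)]|^2=2\varphi_a(|G_{\tan}|)$, and the tangential identity alone gives the same bound with $\omega=K_+$. Together with (8), this proves (10).

For (11), apply the last display to $K_1,K_2$, with $G$ equal to the minimizers in $b(K_1)$ and $b(K_2)$. This bounds $b(K)$. Doubling bounds $\mu(K)$. ∎

### Interpolation

Let $I_Kw$ be the affine function with the same means as $w$ on the faces of $K$. Suppose that $w\in V$, or that $w\in CR(\mathcal T')$ with $\mathcal T'\ge\mathcal T$. Then these pieces define $I_{\mathcal T}w\in CR(\mathcal T)$, and $\nabla I_Kw=\langle\nabla w\rangle_K$. For $K\in\mathcal T$, $a\ge0$ and $Q\in\mathbb R^d$,

$$\int_K\varphi_a(|w-I_Kw|/h_K)\lesssim\int_K\varphi_a(|\nabla w-Q|).\tag{12}$$

To see this, subtract an affine function so that $Q=0$. Let $K^l(x)$ be the descendant of $K$, $l$ generations down, that contains $x$. A child shares a whole face with its parent, so their interpolants agree at the barycentre of that face. The piecewise interpolants converge to $w$ in $L^1(K)$. Telescoping therefore gives, almost everywhere,
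$$|w-I_Kw|(x)\lesssim h_K\sum_{l\ge0}2^{-l/d}\langle|\nabla w|\rangle_{K^l(x)}.$$
Jensen's inequality, applied to the sum and to the means, yields (12).

For $v\in CR(\mathcal T)$ define $\mathcal Av\in S^1_0(\mathcal T)$ by averaging at interior vertices. Define the conforming companion
$$\mathcal Cv=\mathcal Av+\sum_{S\text{ interior}}\langle v-\mathcal Av\rangle_S\,\chi_S\in V .$$
Then $I_{\mathcal T}\mathcal Cv=v$, and both operators are the identity on $S^1_0(\mathcal T)$. The jumps and boundary values of $v$ vanish at face barycentres. Hence, on $K$ and for $\tilde v\in\{\mathcal Av,\mathcal Cv\}$,

$$h_K^{-1}|v-\tilde v|+|\nabla(v-\tilde v)|\lesssim\sum_{S\cap K\ne\emptyset}|[\nabla v]_S|\lesssim\sum_{K'\in N(K)}|\nabla v|_{K'}.\tag{13}$$

By (N2) and (9), this implies

$$|K|\,\varphi_{|\nabla v|_K}\big(\|\nabla(v-\tilde v)\|_{L^\infty(K)}\big)\lesssim j_{\mathcal T}(N(K);\nabla v).\tag{14}$$

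Put $\bar u=I_{\mathcal T}u$ for Crouzeix–Raviart elements and $\bar u=\mathcal AI_{\mathcal T}u$ for Lagrange elements. From now on we write
$$G=\nabla u_{\mathcal T},\qquad\bar G=\nabla\bar u,\qquad X(K)=\int_K|F(G)-F(\bar G)|^2 .$$
The next lemma localizes the a priori estimates of [St].

**Lemma 5.** *We have*

$$\int_K|F(\nabla u)-F(\bar G)|^2\lesssim e(N^2(K)),\qquad j_{\mathcal T}(K;\bar G)\lesssim e(N^3(K)).\tag{15}$$

*If $v\in V_{\mathcal T}$ and $\nabla v$ vanishes outside $\mathcal S\subset\mathcal T$, then*

$$\int(A(G)-A(\bar G))\cdot\nabla v\le\varepsilon\int\varphi_{|\bar G|}(|\nabla v|)+C_\varepsilon\,e(N^4(\mathcal S)).\tag{16}$$

*In particular, $X(\mathcal T)+D_{\mathcal T}(\mathcal T)\lesssim E(\mathcal T)$.*

*Proof.* By (N2) and Jensen's inequality, $|K|\,|F(\langle\nabla u\rangle_K)-F(Q)|^2\lesssim\int_K|F(\nabla u)-F(Q)|^2$ for every $Q$. Hence $\int_K|F(\nabla u)-F(\nabla I_{\mathcal T}u)|^2\lesssim e(K)$. Now (10) and (14), with $v=I_{\mathcal T}u$, give the first bound in (15). Another application of (10) gives the second.

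The gradients of $v$ and $\mathcal Cv$ have the same element means. So the left side of (16) equals
$$\int f(v-\mathcal Cv)+\int(A(\nabla u)-A(\bar G))\cdot\nabla\mathcal Cv .$$
By (13), this is at most a constant times
$$\sum_{K'\in\mathcal S}\ \sum_{K\in N(K')}|\nabla v|_{K'}\int_K\big(h_K|f|+|A(\nabla u)-A(\bar G)|\big).$$
Apply Young's inequality with shift $|\bar G_{K'}|$. In the conjugate terms, change the shift to $|\bar G_K|$ by (9). Then (N2), (N3) and (15) give (16).

For the last claim take $v=u_{\mathcal T}-\bar u$ and use (N2) and (15). ∎

### Reliability

**Lemma 6.** *If $\mathcal T\le\mathcal T'$ and $\mathcal R=\mathcal T\setminus\mathcal T'$, then $D(\mathcal T,\mathcal T')\lesssim\eta_{\mathcal T}(N^2(\mathcal R))$. Moreover, $D_{\mathcal T}(\mathcal T)\lesssim\eta_{\mathcal T}(\mathcal T)$.*

*Proof.* Put $u'=u_{\mathcal T'}$. For the second claim read $u'=u$, $V_{\mathcal T'}=V$, $I_{\mathcal T'}=\mathrm{id}$ and $\mathcal R=\mathcal T$. Let $D'$ be the quantity to be bounded, and put $w=u'-u_{\mathcal T}$ and $I=I_{\mathcal T}$. By (N2),
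$$D'\approx\int(A(\nabla u')-A(G))\cdot\nabla w\approx\int\varphi_{|G|}(|\nabla w|).$$
For $v\in V_{\mathcal T'}$, the function $v-Iv$ vanishes outside $\mathcal R$. Young's inequality and (12) give, for any $Q$ that is piecewise constant on $\mathcal T$,

$$\Big|\int f(v-Iv)\Big|\le\varepsilon\int\varphi_{|G|}(|\nabla v-Q|)+C_\varepsilon\mu_{\mathcal T}(\mathcal R).\tag{17}$$

*Crouzeix–Raviart elements.* Following the linear argument of [CP], put $y=I_{\mathcal T'}\mathcal Cu_{\mathcal T}-u_{\mathcal T}$. This function vanishes outside $\mathcal R$, and its gradient consists of averages of $\nabla(\mathcal Cu_{\mathcal T}-u_{\mathcal T})$. By (14),
$$\int\varphi_{|G|}(|\nabla y|)\lesssim\eta_{\mathcal T}(N(\mathcal R)).$$
The function $v=w-y$ lies in $V_{\mathcal T'}$. Testing the equation for $u'$ with $v$ and that for $u_{\mathcal T}$ with $Iv$ gives
$$D'\approx\int f(v-Iv)+\int(A(\nabla u')-A(G))\cdot\nabla y .$$
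By (17) and Young's inequality, the right side is at most $\varepsilon D'+C_\varepsilon\eta_{\mathcal T}(N(\mathcal R))$.

*Lagrange elements.* Put $z=Iw-\mathcal AIw\in CR(\mathcal T)$. It vanishes outside $N(\mathcal R)$. Testing the two equations with $w$ and $\mathcal AIw$ gives
$$D'\approx\int f(w-Iw)+\int fz-\int A(G)\cdot\nabla z .$$
The first term is bounded by (17). After elementwise integration by parts, (13) bounds the other two by a constant times
$$\sum_{K\in N(\mathcal R)}\ \sum_{K'\in N(K)}\langle|\nabla w|\rangle_{K'}\Big(\int_Kh_K|f|+h_K\int_{\partial K\cap\Omega}|[A(G)]|\Big).$$
Young's inequality with shift $|G_{K'}|$, Jensen's inequality, (9) and (N2) bound this by $\varepsilon D'+C_\varepsilon\eta_{\mathcal T}(N^2(\mathcal R))$.

In both cases we absorb $\varepsilon D'$. ∎

We also have $b(K)+\mathrm{osc}(K)\approx e(K)$, as in [DK, St]. Indeed, let $Q$ be the minimizer in $b(K)$. By (N3), the shifts $|\nabla u|$ and $|Q|$ can be exchanged at the cost of $b(K)$. Jensen's inequality then gives $\mathrm{osc}(K)\lesssim e(K)$. Conversely, if $\chi_K$ is the element bubble with mean one, then
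$$\langle f\rangle_K=\big\langle(\langle f\rangle_K-f)\chi_K\big\rangle_K+\big\langle(A(\nabla u)-A(Q))\cdot\nabla\chi_K\big\rangle_K ,$$
and Jensen's inequality gives $\mu(K)\lesssim b(K)+\mathrm{osc}(K)$.

Combining this with $b(K)\le D_{\mathcal T}(K)$, (8), (10) and Lemmas 5 and 6, we obtain

$$\mathrm{Err}(\mathcal T)\approx E(\mathcal T)\approx\eta_{\mathcal T}(\mathcal T).\tag{18}$$

### Quasi-orthogonality and convergence

**Lemma 7.** *For any meshes $\mathcal T^0\le\dots\le\mathcal T^m$ and any $\varepsilon>0$,*
$$\sum_{i<m}D(\mathcal T^i,\mathcal T^{i+1})\le\varepsilon\sum_{i<m}E(\mathcal T^i)+C_\varepsilon E(\mathcal T^0).$$

*Proof.* Let $J(v)=\int\varphi(|\nabla v|)-\int fv$, and use the notation of Lemma 6, including the case $u'=u$. For Lagrange elements, (N2) gives $D'\approx J(u_{\mathcal T})-J(u')$. The sum telescopes, and Lemma 5 gives the claim.

For Crouzeix–Raviart elements, test the equation for $u_{\mathcal T}$ with $Iu'-u_{\mathcal T}$. This gives
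$$J(u')-J(u_{\mathcal T})=\int\big(\varphi(|\nabla u'|)-\varphi(|G|)-A(G)\cdot(\nabla u'-G)\big)-\int f(u'-Iu').$$
The first integral is $\approx D'$. We bound the second by (17) with $Q=G$. For $u'=u$ we obtain $|J(u)-J(u_{\mathcal T})|\lesssim E(\mathcal T)$. For $u'=u_{\mathcal T'}$ we obtain, with fixed $c,C>0$,
$$cD(\mathcal T,\mathcal T')\le J(u_{\mathcal T'})-J(u_{\mathcal T})+C\mu_{\mathcal T}(\mathcal R).$$
By (8), Lemma 5 and the reduction of $\mu$ under bisection,
$$\mu_{\mathcal T}(\mathcal R)\le C_\varepsilon\big(\mu(\mathcal T)-\mu(\mathcal T')\big)+\varepsilon E(\mathcal T).$$
Summation proves the claim. ∎

Next let $\mathcal T\le\mathcal T'$, $\mathcal S\subset\mathcal T$ and $\mathcal S'\subset\mathcal T'$. Suppose that each $K'\in\mathcal S'$ lies in some $K\in\mathcal S$ with $h_{K'}\le\tau h_K$. Then

$$\begin{aligned}j_{\mathcal T'}(\mathcal S';\nabla u_{\mathcal T'})&\le(1+\varepsilon)\tau\,j_{\mathcal T}(\mathcal S;\nabla u_{\mathcal T})+C_\varepsilon D(\mathcal T,\mathcal T'),\\ \eta_{\mathcal T'}(\mathcal S')&\lesssim\tau\,\eta_{\mathcal T}(\mathcal S)+D(\mathcal T,\mathcal T').\end{aligned}\tag{19}$$

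The first line follows from the triangle inequality and scaling, because $F(\nabla u_{\mathcal T})$ jumps only on faces of $\mathcal T$. For the second we may assume $\tau\le1$. We then also use (N3) and $\varphi_a^*(\tau t)\le\tau\varphi_a^*(t)$.

**Lemma 8.** *Let $\mathcal T^0\le\mathcal T^1\le\dots$ be meshes such that each $\mathcal R_k=\mathcal T^k\setminus\mathcal T^{k+1}$ satisfies the criterion (4) on $\mathcal T^k$. Then $\sum_{l\ge k}E(\mathcal T^l)\le C_\theta E(\mathcal T^k)$.*

*Proof.* We follow the scheme of [CFPP]; constants may depend on $\theta$. Put
$$\zeta_k(K)=j_{\mathcal T^k}(K;\nabla u_{\mathcal T^k})+\mu(K),\qquad z_k=\zeta_k(\mathcal T^k)\lesssim E(\mathcal T^k).$$
By (18), (4) and (8), $E(\mathcal T^k)\le C_\varepsilon\zeta_k(\mathcal R_k)+\varepsilon E(\mathcal T^k)$. Hence $\zeta_k(\mathcal R_k)\approx z_k\approx E(\mathcal T^k)$.

Apply (19) with $\tau=1$ to the unrefined elements and with $\tau=2^{-1/d}$ to the others. For small $\varepsilon$ and some $q<1$,
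$$z_{k+1}\le(1+\varepsilon)\big(z_k-(1-2^{-1/d})\zeta_k(\mathcal R_k)\big)+C_\varepsilon D(\mathcal T^k,\mathcal T^{k+1})\le qz_k+CD(\mathcal T^k,\mathcal T^{k+1}).$$
Sum over finitely many steps, apply Lemma 7, and absorb its first term. ∎

## 6. Concentration of the estimator

We first treat meshes that are geometrically graded towards finitely many points. Apart from a bounded number of elements per point, such a mesh consists of long annuli, and we show that these carry little error. The geometry resembles the ring decompositions of [CDPX].

**Lemma 9.** *Let $s\ge1$, and let $Z_0\subset\overline\Omega$ be finite and nonempty. Suppose that $\operatorname{dist}(K,Z_0)\le sh_K$ for all $K\in\mathcal T$. Let $\mathcal T^\circ$ be the set of elements that miss $Z_0$. Then for each integer $m\ge1$ there is $\mathcal M\subset\mathcal T$ with*
$$\#\mathcal M\le C_{s,m}\,\#Z_0,\qquad\eta_{\mathcal T}(\mathcal T\setminus\mathcal M)\le C_s\big(E(\mathcal T)/m+e(\mathcal T^\circ)\big).$$

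*Proof.* **Step 1: disjoint annuli.** Let $Z$ consist of all vertices of those elements that contain a point of $Z_0$ or a vertex of $\mathcal T_0$. Then $\#Z\lesssim\#Z_0$ and $\operatorname{diam}Z=\operatorname{diam}\Omega$. By (M1) and (2), an element containing a point of $Z_0$ nearest to $K$ has size $\lesssim sh_K$. So $\operatorname{dist}(K,Z)\lesssim sh_K$ for all $K\in\mathcal T$.

For each $Y\subsetneq Z$ with $\#Y\ge2$ fix $z_Y\in Y$, and put
$$r_Y=\operatorname{diam}Y,\qquad R_Y=\operatorname{dist}(Y,Z\setminus Y),\qquad U_Y(t)=\{x:\ t\,r_Y<|x-z_Y|<R_Y/t\}.$$
Let $x\in U_Y(4)$ and $\rho=|x-z_Y|$. The points of $Y$ have distance between $3\rho/4$ and $5\rho/4$ from $x$, while all other points of $Z$ have distance greater than $3\rho$. Thus
$$Y=\{z\in Z:\ |z-x|\le2\operatorname{dist}(x,Z)\}.$$
So the annuli $U_Y(4)$ are pairwise disjoint and miss $Z$.

By (2), $h_K\lesssim|x-z_Y|+r_Y$ for all $x\in K\in\mathcal T$; if $z_Y\in K$, apply (2) to $z_Y$ and a second point of $Y$. Hence $|x-z_Y|+r_Y$ varies by a bounded factor on each element. Consequently there is $\Lambda\ge4$, depending only on $\mathcal T_0$, such that

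$$x\in K,\quad|x-z_Y|\ge\Lambda r_Y,\quad y\in K'\in N^4(K)\quad\Longrightarrow\quad\Lambda^{-1}<\frac{|y-z_Y|}{|x-z_Y|}<\Lambda.\tag{20}$$

We also take $\Lambda$ so large that no component of $\partial\Omega$ fits into a ball of radius $\Lambda^{-1}\operatorname{diam}\Omega$.

**Step 2: choice of radii.** Put $t_i=\Lambda^{2i}$ for $1\le i\le m$. Let $\Sigma_i(Y)$ be the set of elements meeting $\partial U_Y(t_i)$; it is empty if the annulus is empty. By (20), the elements of $N(\Sigma_i(Y))$ lie in $U_Y(t_i/\Lambda)\setminus U_Y(\Lambda t_i)$. These sets are disjoint for distinct pairs $(i,Y)$. By Lemma 5 we can fix $i$ with

$$\sum_YX\big(N(\Sigma_i(Y))\big)\lesssim E(\mathcal T)/m.\tag{21}$$

Let $\mathcal I(Y)$ be the set of elements contained in $U_Y(t_i)$, and put $\mathcal I=\bigcup_Y\mathcal I(Y)$.

**Step 3: a discrete cut-off.** Fix $Y$ with $U_Y(t_i)\neq\emptyset$, and write
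$$\Sigma=\Sigma_i(Y),\qquad w=u_{\mathcal T}-\bar u,\qquad\Xi=X(N(\Sigma))+e(N^4(\Sigma)).$$
Let $B$ be one of the two open balls whose spheres bound the annulus, and let $\rho$ be its radius. An element meeting $\partial B$ satisfies $\rho/s\lesssim h_K\lesssim\rho$ by Step 1. By volume comparison, there are at most $C_s$ such elements.

By *nodes* we mean vertices for Lagrange elements and face barycentres for Crouzeix–Raviart elements. In both cases face neighbours share a node. We choose a constant $c_B$ as follows.

* If $\partial B$ misses $\partial\Omega$, then $\overline B\subset\Omega$ by the choice of $\Lambda$. Let $c_B$ be the value of $w$ at a node of an element meeting $\partial B$.
* If $\partial B$ meets $\partial\Omega$, let $c_B=0$.

Every $K$ meeting $\partial B$ is the start of a chain of at most $C_s$ face neighbours $K_l\in N(\Sigma)$ whose last member has a node where $w=c_B$. To find it, follow an arc in $\partial B$ from $K$ to the chosen element in the first case, or up to its first point on $\partial\Omega$ in the second. The elements meeting this arc form a touching chain, which (M1) turns into a chain of face neighbours.

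Define $v^B$ by the nodal values $w-c_B$ at nodes in $B$, and $0$ at all other nodes. In both cases $v^B$ vanishes at boundary nodes, so $v^B\in V_{\mathcal T}$. On an element that misses $\partial B$, its gradient is $\nabla w$ inside $B$ and $0$ outside. If $K$ meets $\partial B$, its chain gives $|\nabla v^B|_K\le C_s\sum_l|\nabla w|_{K_l}$. Changing shifts along the chain yields
$$|K|\,\varphi_{|\bar G_K|}(|\nabla v^B|_K)\le C_s\sum_l\big(X(K_l)+j_{\mathcal T}(K_l;\bar G)\big).$$

Let $v$ be the function $v^B$ of the outer ball minus that of the inner ball. Then $\nabla v=\nabla w$ on $\mathcal I(Y)$, and $\nabla v=0$ outside $\mathcal I(Y)\cup\Sigma$. By (15),
$$\sum_{K\in\Sigma}\int_K\varphi_{|\bar G|}(|\nabla v|)\le C_s\,\Xi .$$

**Step 4: the error in the annuli.** Insert $v$ into (16). On the left side, the integral over $\mathcal I(Y)$ is $\approx X(\mathcal I(Y))$. By Young's inequality, the integral over $\Sigma$ has modulus at most $C_s\Xi$. Taking $\varepsilon$ small gives
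$$X(\mathcal I(Y))\le C_s\Big(X(N(\Sigma))+e\big(N^4(\mathcal I(Y)\cup\Sigma)\big)\Big).$$
By (20), the elements of $N^4(\mathcal I(Y)\cup\Sigma)$ lie in $U_Y(4)$. These families are therefore disjoint for different $Y$. Their elements miss $Z$ and so belong to $\mathcal T^\circ$. Summing over $Y$ and using (21),
$$X(\mathcal I)\le C_s\big(E(\mathcal T)/m+e(\mathcal T^\circ)\big).$$

Put $\mathcal M=N(\mathcal T\setminus\mathcal I)$. If $K\notin\mathcal M$, then $N(K)\subset\mathcal I$. So (10) and (15) give
$$\eta_{\mathcal T}(\mathcal T\setminus\mathcal M)\lesssim X(\mathcal I)+e(N^2(\mathcal I)).$$
Since $N^2(\mathcal I)\subset\mathcal T^\circ$, this is the required estimate.

**Step 5: counting.** It remains to show $\#(\mathcal T\setminus\mathcal I)\le C_{s,m}\#Z$. The number of elements meeting $Z$ is $\lesssim\#Z$.

Let $K\notin\mathcal I$ miss $Z$. Let $z\in Z$ be nearest to $K$, and put $\rho=\operatorname{dist}(K,z)$. Then $h_K\lesssim\rho\lesssim sh_K$. The point $z$ is a vertex of an element all of whose vertices lie in $Z$. By (2), there is therefore $z'\in Z\setminus\{z\}$ with $|z'-z|\lesssim\rho$.

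For $\Gamma=\Gamma(m)$ large enough, there is $y\in Z$ with
$$\rho/\Gamma\le|y-z|\le\Gamma\rho .$$
Otherwise the set $Y=\{y\in Z:|y-z|<\rho/\Gamma\}$ contains $z$ and $z'$. It satisfies $r_Y\le2\rho/\Gamma<\operatorname{diam}Z$, so $Y\ne Z$, and $R_Y\ge(\Gamma-1)\rho$. Since $|x-z_Y|\approx\rho$ on $K$, we would get $K\subset U_Y(t_m)\subset U_Y(t_i)$, contrary to $K\notin\mathcal I$.

Enumerate $Z$ in farthest-point order. That is, $z_1$ is arbitrary, $\rho_1=\infty$, and $z_l$ maximizes $\rho_l=\operatorname{dist}(z_l,\{z_1,\dots,z_{l-1}\})$. The numbers $\rho_l$ are nonincreasing.

Put $\ell=|y-z|$. Every point of $Z$ lies within $\ell/3$ of the initial segment $\{z_l:\rho_l>\ell/3\}$. So this segment contains a point within $\ell/3$ of $y$ and a different point within $\ell/3$ of $z$. The later of the two, $z_l$, satisfies
$$\ell/3<\rho_l\le5\ell/3,\qquad|z_l-z|\le4\ell/3 .$$
Thus $h_K\approx\rho_l$ and $\operatorname{dist}(K,z_l)\lesssim\rho_l$, with constants depending on $s$ and $m$. By volume comparison, each index $l$ serves at most $C_{s,m}$ elements $K$. ∎

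We now reduce an arbitrary mesh to a graded one. We do so by finding a graded coarsening with almost the same discrete solution. This coarsening is used only in the proof.

**Proposition 10.** *Let $\varepsilon\in(0,1)$, $\mathcal T\in\mathbb T$, and $\lambda>0$ with $g_1(\lambda)<E(\mathcal T)$. Then there is $\mathcal M\subset\mathcal T$ with*
$$\#\mathcal M\le C_\varepsilon\,g_1(\lambda)/\lambda,\qquad\eta_{\mathcal T}(\mathcal T\setminus\mathcal M)\lesssim\varepsilon E(\mathcal T)+C_\varepsilon\,g_1(\lambda).$$

*Proof.* **Step 1: the points.** The set $\{K\in\mathbb K:e(K)>\lambda\}$ is nonempty, since $g_1(\lambda)<E(\mathcal T)$. It is finite, since $e(K)$ is bounded by the integral over $K$ of a fixed integrable function.

The members that are minimal under inclusion do not overlap, and their children satisfy $e\le\lambda$. Let $Z_0$ be the set of barycentres of these minimal members. By (11),
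$$\lambda\,\#Z_0\lesssim g_1(\lambda).$$
Every simplex in $\mathbb K$ that misses $Z_0$ satisfies $e(K)\le\lambda$.

**Step 2: graded coarsenings.** For $s\ge1$ put
$$\mathcal B_s=\{K\in\mathcal B(\mathcal T):\operatorname{dist}(K,Z_0)\le sh_K\}.$$
This set is closed under taking ancestors. Starting from $\mathcal T_0$, apply $\mathrm{refine}$ to one element of $\mathcal B_s$ at a time, for as long as the current mesh contains one. The result is the coarsest mesh $\mathcal T[s]$ in which all of $\mathcal B_s$ is bisected. Hence $\mathcal T[s]\le\mathcal T[s']\le\mathcal T$ for $s\le s'$. By (M3) and by construction, respectively,

$$\operatorname{dist}(K,Z_0)\lesssim sh_K\ \ \text{for }K\in\mathcal T[s],\qquad\operatorname{dist}(K,Z_0)>sh_K\ \ \text{for }K\in\mathcal T[s]\setminus\mathcal T.\tag{22}$$

In particular the elements of $\mathcal T[s]\setminus\mathcal T$ miss $Z_0$, so
$$E(\mathcal T[s])\le E(\mathcal T)+g_1(\lambda)\le2E(\mathcal T).$$

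**Step 3: a coarsening with almost the same solution.** Apply Lemma 7 to the meshes $\mathcal T[\varepsilon^{-i}]$, $0\le i\le m$. The sum of the $m$ increments is at most $2(\varepsilon m+C_\varepsilon)E(\mathcal T)$. Take $m=\lceil C_\varepsilon/\varepsilon\rceil$. Then for some $s=\varepsilon^{-i}$ with $i<m$, the meshes $\mathcal T'=\mathcal T[s]$ and $\mathcal T''=\mathcal T[s/\varepsilon]$ satisfy
$$D(\mathcal T',\mathcal T'')\le4\varepsilon E(\mathcal T).$$

Put $\mathcal R=\mathcal T''\setminus\mathcal T$, and take neighbourhoods in $\mathcal T''$. Let $K_0\in\mathcal R$, $K\in N^2(K_0)$ and $K\subset K'\in\mathcal T'$. By (22),
$$\varepsilon^{-1}sh_K\lesssim\operatorname{dist}(K_0,Z_0)\lesssim h_{K'}+\operatorname{dist}(K',Z_0)\lesssim sh_{K'} .$$
Thus $h_K\lesssim\varepsilon h_{K'}$. Now Lemma 6, (19) and (18) give

$$D(\mathcal T'',\mathcal T)\lesssim\eta_{\mathcal T''}(N^2(\mathcal R))\lesssim\varepsilon\,\eta_{\mathcal T'}(\mathcal T')+D(\mathcal T',\mathcal T'')\lesssim\varepsilon E(\mathcal T).\tag{23}$$

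**Step 4: conclusion.** By (22), Lemma 9 applies to $\mathcal T''$ with a grading constant that depends only on $\varepsilon$. The elements of $\mathcal T''$ that miss $Z_0$ contribute at most $g_1(\lambda)$ to $E(\mathcal T'')$. Choosing the integer in Lemma 9 large, we obtain $\mathcal M''\subset\mathcal T''$ with
$$\#\mathcal M''\le C_\varepsilon\#Z_0,\qquad\eta_{\mathcal T''}(\mathcal T''\setminus\mathcal M'')\le\varepsilon E(\mathcal T)+C_\varepsilon g_1(\lambda).$$
Put $\mathcal M=\mathcal M''\cap\mathcal T$. Every element of $\mathcal T\setminus\mathcal M$ lies in an element of $(\mathcal T''\setminus\mathcal M'')\cup\mathcal R$. So (19) with $\tau=1$ gives
$$\eta_{\mathcal T}(\mathcal T\setminus\mathcal M)\lesssim\eta_{\mathcal T''}(\mathcal T''\setminus\mathcal M'')+\eta_{\mathcal T''}(\mathcal R)+D(\mathcal T'',\mathcal T).$$
By (23), this proves the proposition. ∎

## 7. Proof of Theorem 1

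Part (a) is (18).

Write $E_k=E(\mathcal T_k)$. Lemma 8 gives $\sum_{l\ge k}E_l\le C_\theta E_k$. These tail sums therefore contract by the factor $1-1/C_\theta$, which proves (b).

For (c) we apply Lemma 3 with $g=g_1$ and $a_k=E_k$. Condition (i) has just been shown. If $E_k=0$, then $\mathcal M_k=\emptyset$ and (ii) is trivial. Otherwise let $g_1(\lambda)\le\kappa E_k$. By Proposition 10 and (18), there is $\mathcal M\subset\mathcal T_k$ with
$$\#\mathcal M\le C_\varepsilon E_k/\lambda,\qquad\eta_{\mathcal T_k}(\mathcal T_k\setminus\mathcal M)\le(C\varepsilon+C_\varepsilon\kappa)\,\eta_{\mathcal T_k}(\mathcal T_k).$$
Choose first $\varepsilon$ and then $\kappa$ so that $C\varepsilon+C_\varepsilon\kappa\le1-\theta$. Then $\mathcal M$ satisfies (4), so
$$\#\mathcal M_k\le C_{\min}C_\varepsilon E_k/\lambda .$$
This is (ii). Lemma 3 and (18) now give (1).

For (d), start from $\mathcal T$ and refine $m$ times with all elements marked. Call the result $\widehat{\mathcal T}$. Lemma 8, the monotonicity of $E$ and (18) give $\mathrm{Err}(\widehat{\mathcal T})\lesssim\mathrm{Err}(\mathcal T)/m$. The mesh $\mathcal T$ can be reached from $\mathcal T_0$ by marking at most $n(\mathcal T)$ elements in total, so (M2) gives $\#\widehat{\mathcal T}\le C_m\#\mathcal T$. Fix $m$ so large that the factor $1/m$ cancels the constant in (1), and apply (c) to $\widehat{\mathcal T}$. ∎
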